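\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\loss}{\mathsf{d}}
\newcommand{\lf}{\lambda^{\flat}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{No blow-up by arbitrarily small forcing\\ for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

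\begin{document}
\maketitle

\begin{abstract}
We show that blow-up for the periodic three-dimensional Navier--Stokes equations can always be prevented by a change of the force that is arbitrarily small in $L^2_tH^{-1}_x$, the norm of Leray's theory. The viscosity is fixed and the data are arbitrary. As a consequence, for Baire-generic forces and initial data in the energy class, the Leray--Hopf solution is unique, satisfies the energy equality and depends continuously on the data. The small force seeds and steers thin jets, which draw their energy from the flow and give it up to viscosity.
\end{abstract}

\section{Introduction}

We study the Navier--Stokes equations on $\T^3=\R^3/\mathbb{Z}^3$,
\begin{equation}\label{NS}
\partial_tu+\PP[u\cdot\nabla u]=\nu\Delta u+f,\qquad u(0)=u_0,
\end{equation}
where $\PP$ is the Leray projector and $\nu>0$. We ask how large a perturbation must be in order to remove all singularities. We prove that, in the norm that controls the energy it supplies, it can be as small as we wish.

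\textbf{Deterministic Navier--Stokes equations:} Global Leray--Hopf solutions exist for $u_0\in L^2$ and $f\in L^2_tH^{-1}_x$, see \cite{Tem}. They need not be unique for singular forces \cite{ABC}. Blow-up with a smooth force was recently constructed by OpenAI, see \cite{LR} for a simplified proof. It was deduced in \cite{CCN,CC} that the forces producing blow-up are dense in supercritical norms.

\textbf{No blow-up by noise:} Bagnara, Maurelli and Xu \cite{BMX} showed that a superlinear It\^o noise makes the Euler equations globally regular; see \cite{BK} for a related result on \eqref{NS}. Large linear noises give regularity with high probability \cite{GV,FL,Agr}. In these works the perturbation dominates the nonlinearity when it acts, so they do not tell whether a singularity of \eqref{NS} can resist small perturbations. For thermal noise the relevant size of a perturbation is its Cameron--Martin norm, which is the $L^2_tH^{-1}_x$ norm, see \cite{GHW}.

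\textbf{Generic solvability:} The closest earlier results concern weaker norms. Fursikov proved that the forces with a global strong solution are dense in $L^q_tH^{-1}_x$ for $q<4/3$ (\cite{Fur}, see also \cite{Tem}). Sohr and von Wahl \cite{SvW} proved density in $L^s_tL^q_x$ for $2/s+3/q>4$. These norms do not control the work done by the force, and weak--strong stability is not available in them. To our knowledge the case $L^2_tH^{-1}_x$ has remained open.

\textbf{Main result and idea of the proof:} Informally (see Theorems \ref{thm:main} and \ref{thm:generic}), we show:
\begin{enumerate}[i)]
\item \textit{For every $u_0\in H^1$, the smooth forces for which \eqref{NS} has a global strong solution are dense in $L^2(0,\infty;H^{-1})$.}
\item \textit{For a residual set of data and forces of finite energy, \eqref{NS} is globally well posed in the Leray--Hopf class.}
\end{enumerate}

Call the squared norm of the extra force its cost. Let $E(u,S)$ be the energy of the part of $u$ that evolves at a rate faster than $S$. The proof has three parts.

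First, the fast part can be removed at a cost $CE(u,S)$. Repeating this keeps the solution smooth, but the total cost need not be small.

Second, if the fast part has a large Reynolds number, then a fixed fraction of $E(u,S)$ can be dissipated at a cost $\varepsilon E(u,S)$. We seed a bundle of thin jets and steer it, so that its Reynolds stress damps the fastest eddies. Its energy then grows exponentially at the expense of the flow. Steering does no work and turns out to be almost free. So is the final loss of the jets' energy through viscous friction.

Third, we use the second mechanism whenever it applies, and otherwise the first one at a very high rate $N$. The energy inequality then bounds $\sum_S\int SE(u,S)\,dt$, summed over dyadic $S\le N$, independently of $N$. Hence at some rate the energy flux is small, and little energy reaches the rate $N$.

We borrow the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}, Isett's gluing of exact solutions \cite{Ise}, and the logarithmic estimate of Beale, Kato and Majda \cite{BKM}. Multi-phase flows were used to dissipate energy by Shnirelman \cite{Shn}. Fast jets and single moving building blocks appear in convex integration in \cite{BCV,BCK}. The Baire argument leading from i) to ii) is the one used for the 2D Euler equations in \cite{Lio,Gal}.

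\textbf{Organization of the paper:} Section 2 states the results. Section 3 collects weighted estimates. Section 4 contains the first part of the proof, Sections 5 and 6 the second, and Section 7 the third. Four technical lemmas are proved in the Appendix.

\section{Assumptions and Main Results}

Let $H$ be the space of divergence-free fields in $L^2(\T^3)$ with zero mean, with norm $\|\cdot\|$. Let $V=H\cap H^1$, with norm $\|\nabla u\|$, and let $V'$ be its dual.

\begin{theorem}\label{thm:main}
Let $\nu,T,\varepsilon>0$, and let $u_0\in H$ and $f:[0,T]\to H$ be smooth in all variables. There is a smooth force $\tilde f$, equal to $f$ near $t=0$, such that $\|\tilde f-f\|_{L^2(0,T;V')}<\varepsilon$ and \eqref{NS} with data $(u_0,\tilde f)$ has a smooth solution on $[0,T]$.
\end{theorem}

Let $\mathcal F=L^2(0,\infty;V')$. A Leray--Hopf solution is a weak solution in $C_w([0,\infty);H)\cap L^2(0,\infty;V)$ satisfying the energy inequality from time $0$. We call $(u_0,f)\in H\times\mathcal F$ \emph{well posed} if it has exactly one Leray--Hopf solution $u$, this solution lies in $C([0,\infty);H)$ and satisfies the energy equality, and all Leray--Hopf solutions whose data converge to $(u_0,f)$ converge to $u$ in $L^\infty H\cap L^2V$.

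\begin{theorem}\label{thm:generic}
Let $\nu>0$.
\begin{enumerate}[a)]
\item For every $u_0\in V$, the forces in $C_c^\infty((0,\infty)\times\T^3)$ with a global strong solution are dense in $\mathcal F$.
\item For every $u_0\in V$, the pair $(u_0,f)$ is well posed for a residual set of $f\in\mathcal F$.
\item The well-posed pairs are residual in $H\times\mathcal F$. In particular there are arbitrarily small $f\in\mathcal F$ such that $(u_0,f)$ is well posed for a residual set of $u_0\in H$.
\end{enumerate}
\end{theorem}

\begin{remark}
The force $\tilde f$ is deterministic and depends on the data. We claim neither smallness in stronger norms nor almost sure regularity under a prescribed noise.
\end{remark}

By scaling we take $\nu=1$. We fix $f$, extended smoothly to $[0,T+1]$, and put
\[
\NN(u)=\partial_tu+\PP\Div(u\otimes u)-\Delta u-f .
\]
A \emph{path} is an $H$-valued function that is Lipschitz in time with values in every $C^k$. Its \emph{cost} is $\int\|\NN(u)\|_{V'}^2dt$. A path with $\NN(u)=0$ is a \emph{solution}. An \emph{Euler solution} is defined in the same way, without $\Delta u$. After mollification in time, Theorem \ref{thm:main} asks for a path of small cost that starts at $u_0$ and is a solution near $t=0$. We shift time freely. Constants depending on $f$ are written $C_f$.

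To \emph{normalize $S=1$} means to replace $u$ by $S^{-1/2}u(t/S,x/\sqrt S)$. This multiplies energies and costs by the same factor. Our constants do not depend on the size of the rescaled torus.

\section{Weighted Estimates}

Let $\Delta_j$, $j\ge0$, be Littlewood--Paley multipliers with real even symbols supported in $\{2^{j-1}\le|k|\le2^{j+1}\}$, such that $\sum\Delta_j^2=\Id$ on functions of zero mean. Write $v_j=\Delta_jv$ and $r_j=2^{-j}$; these lengths are rescaled with the torus. Let $\RR$ be the usual symmetric antidivergence, of order $-1$, and $\MM$ the centred maximal operator on $\R^3$. Put
\[
K_j(x)=r_j^{-3}(1+|x|/r_j)^{-A},\qquad P_\ell(x)=\ell^{-3}(1+|x|/\ell)^{-7/2},
\]
where $A$ is as large as we need and may change from line to line.

A \emph{weight} is a positive periodic function $\lambda$ such that
\begin{equation}\label{weight}
\lambda(y)\lesssim\lambda(x)\big(1+|x-y|/\lambda(x)\big)^{9/14},\qquad \MM(\lambda^{17/10})\lesssim\lambda^{17/10}.
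\end{equation}
The second bound then holds for all smaller positive powers. Weights are preserved by volume-preserving bi-Lipschitz maps. We write $P_\lambda*g(x)$ for $(P_{\lambda(x)}*g)(x)$. If $\lambda(y)\approx r$, then $|x-y|\gtrsim r(r/\lambda(x))^{5/9}$ when $r\gg\lambda(x)$, and $|x-y|\gtrsim\lambda(x)$ when $r\ll\lambda(x)$. Hence, for $g\ge0$ and any $n\in\R$,
\begin{equation}\label{onescale}
\textstyle\sum_jr_j^nK_j*(1_{\lambda\approx r_j}g)\lesssim\lambda^nP_\lambda*g .
\end{equation}
We use the theorem of Coifman and Rochberg \cite{CR}: $\MM((\MM\phi)^\theta)\le C_\theta(\MM\phi)^\theta$ for $0<\theta<1$. Set $g^\sharp=(\MM(P_\lambda*g)^q)^{1/q}$ with $q=51/50$. Then $g^\sharp\approx g^\sharp(x)$ on $B(x,C\lambda(x))$, and
\[
\MM g^\sharp\lesssim g^\sharp,\qquad \|g^\sharp\|_{L^p}\lesssim\|g\|_{L^p}\ \ (p\ge6/5),\qquad(\lambda^{5/3})^\sharp\lesssim\lambda^{5/3}.
\]

\begin{definition}
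A divergence-free field $v$ is of \emph{type} $(S,\lambda)$ and order $m$ if
\[
|v_j|\lesssim w_j:=Sr_j\min\{(r_j/\lambda)^m,(\lambda/r_j)^{1/2}\}\quad\text{pointwise, for all }j.
\]
For $g\ge0$ we put $W_j[g]=(r_j/\ell)^m\ell^{-2/3}P_\ell*g$, where $\ell=r_j\vee\lambda(x)$. We write $F=O_\lambda(\zeta)$ if $|\nabla^kF|\lesssim\zeta\lambda^{-k}$ for all $k$ up to the current order.
\end{definition}

A field of type $(S,\lambda)$ has $\nabla v=O_\lambda(S)$. The bounds $|z_j|\lesssim W_j[g]$ give $z=O_\lambda(\lambda^{-2/3}P_\lambda*g)$. Each construction below starts from fields of every order and loses a bounded number of derivatives. We therefore take $m$ large and let it decrease without comment. The next three lemmas are proved in the Appendix. Let $\QQ(v)=\sum_j(r_j^{-2}\|v_j\|_{L^4}^4+r_j^{-4}\|v_j\|^2)$.

\begin{lemma}\label{lem:local}
Let $v(0)$ be smooth and of type $(S,\lambda)$, with $S^{-1/2}\le\lambda\le1$ and $S\ge C_f$. The solution and the Euler solution exist on $[0,c/S]$ and are of type $(S,\lambda)$, with $\lambda$ transported by their own flows. The solution satisfies $\QQ(v(t))\lesssim\QQ(v(0))+C_f$ and $\|\nabla^iv(t)\|\lesssim\|\nabla^iv(0)\|+C_f$ for $1\le i\le3$. If $v(0)$ has frequencies $\lesssim\sqrt S$, then also $\|\nabla^iv(0)\|\lesssim\|\nabla^iv(t)\|+C_f$ for $i=1,2$.
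\end{lemma}

In the next two lemmas $S=1$, the time interval is bounded, and $\lambda\gtrsim1$. The functions $\lambda$ and $g$ are transported by a divergence-free field $\bar a$, and all velocity gradients are $\lesssim1$.

\begin{lemma}\label{lem:diff}
Let $\partial_tz+\PP(v\cdot\nabla z+z\cdot\nabla v')-\iota\Delta z=F$, with $\iota\in\{0,1\}$. In each of the following cases, the bounds $|z_j(0)|\lesssim W_j$ and $|F_j|\lesssim W_j+\sum_{|k-j|\le2}K_j*|z_k|$ imply $|z_j(t)|\lesssim W_j$.
\begin{enumerate}[a)]
\item $v=\bar a$ and $W_j=r_j^{-2/3}\lambda^{5/3}$.
\item $|v-\bar a|\lesssim\lambda$, the fields $v,v'$ are of type $(1,\lambda)$ and orders $m-1,m$, and $W_j=W_j[g]$.
\end{enumerate}
In case a), if $z$ is Lipschitz, then $|z|\lesssim\lambda$, and transporting $\lambda$ by $\bar a+z$ gives a comparable weight.
\end{lemma}

\begin{lemma}\label{lem:pot}
Let $a$ and $a+z$ be of type $(1,\lambda)$, with $|a-\bar a|+|z|\lesssim\lambda$ and
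\[
\partial_tz+\PP\Div(a\otimes z+z\otimes a+z\otimes z+R)=\Delta z,\qquad z(0)=\PP\Div Z_0 .
\]
Let $R,Z_0=O_\lambda(\zeta)$ be symmetric, where $\zeta=\lambda^{1/3}g^\sharp$ and $g\lesssim\lambda^{5/3}$. Then $z=\PP\Div Z$ with $Z$ symmetric and $Z=O_\lambda(\zeta)$. Moreover $z=O_\lambda(\zeta/\lambda)$ and $|D_tZ|+\lambda|D_tz|\lesssim\zeta$, where $D_t=\partial_t+a\cdot\nabla$.
\end{lemma}

\section{Removing the Fast Part}

Let $u\in H$ be smooth. For a dyadic cube $I$ of side $r_I=r_j$, define its \emph{rate} $s_I=\sup_I|u_j|/r_I$ and its \emph{energy} $e_I=s_I^2r_I^5$. Since $u_j$ is band-limited, $\sum e_I\approx\|u\|^2$ and $\sum e_I(s_I^2+r_I^{-4})\approx\QQ(u)$. For dyadic $S$ put
\[
E(u,S)=\sum_Ie_I\min\Big\{1,\frac{s_I\vee r_I^{-2}}S\Big\}^2,\qquad
\Theta(u,S)=\sum_Ie_I\min\Big\{1,\frac{r_I^{-2}}S\Big\}^{3/2}.
\]
Thus $E\gg\Theta$ says that the fast part has a large Reynolds number. Define
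\[
\rho_S(x)=\sup_Ir_I\min\{1,s_I/S\}^2\big(1-\operatorname{dist}(x,I)/r_I\big)_+,
\]
\[
\lf_S=(\MM\rho_S^{7/4})^{4/7},\qquad\lambda_S=S^{-1/2}\vee\lf_S,\qquad u^S=\sum_j\PP\Delta_j(1_{r_j>\lambda_S}u_j).
\]

\begin{lemma}\label{lem:trunc}
The function $\lambda_S$ is a weight, $\lambda_{2S}\le\lambda_S\le4\lambda_{2S}$, and $\lf_S\lesssim(\|u\|/S)^{2/5}$. The field $u^S$ is of type $(S,\lambda_S)$, and this remains true if the sets $\{r_j>\lambda_S\}$ are replaced by subsets. With $E=E(u,S)$,
\begin{gather}
S^2\int(\lf_S)^2\lesssim\sum_Ie_I\min\{s_I/S,S/s_I\}^2\le E,\qquad\QQ(u^S)\lesssim S^2E\lesssim\QQ(u),\label{mass}\\
\sum_j\int_{r_j\le\lambda_S}|u_j|^2\lesssim E,\qquad\sum_j\int_{r_j\le\lambda_S}|A_j|^2\lesssim S^{-2}\big(\|\nabla A\|_\infty^2E+\|\nabla^2A\|^2\big)\label{removed}
\end{gather}
for every smooth $A$. For any sets $\Omega_j$, the field $v=\sum\PP\Delta_j(1_{\Omega_j}u_j)$ satisfies
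\begin{equation}\label{drop}
\textstyle\|v\|^2\le\sum_j\int_{\Omega_j}|u_j|^2\le\|u\|^2-\|u-v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\rho_S$ is $1$-Lipschitz, hence so is $\lambda=\lambda_S$. The second bound in \eqref{weight} follows from \cite{CR}, also for $\lf_S$. Since $\lambda\ge\lambda(y)/2$ on $B(y,\lambda(y)/2)$, it gives $\lambda(y)^{47/10}\lesssim\lambda(x)^{17/10}(|x-y|+\lambda(y))^3$. This implies the first bound. The upper bound on $\lf_S$ follows from $s_I\lesssim r_I^{-5/2}\|u\|$.

If $r_I>\lambda(x)$ for some $x\in I$, then $s_I\le S(\lambda(x)/r_I)^{1/2}$ and $r_I^{-2}<S$. This gives the type and the bound on $\QQ(u^S)$. The first bound in \eqref{mass} is the maximal theorem in $L^{8/7}$. In \eqref{removed}, the terms with $r_j\le S^{-1/2}$, and the terms of $u$ with $s_I\ge S$, are bounded directly. For the others use $|u_j|\le Sr_j$, $|A_j|\lesssim r_j\|\nabla A\|_\infty$ and \eqref{mass}. Finally, $(q_j)\mapsto\sum\PP\Delta_jq_j$ is a contraction from $\ell^2L^2$ to $L^2$. Applying this to $v$ and to $u-v$ gives \eqref{drop}.
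\end{proof}

We need the following form of the Mikado construction, proved in the Appendix. In it the viscosity in $\NN$ is an arbitrary $\nu$.

\begin{lemma}\label{lem:mikado}
Let $u$ be a path, $v$ a vector field, and $D_t=\partial_t+v\cdot\nabla$. Let $\vartheta\ge0$, and let $\tilde R$ be symmetric with $|\tilde R|\le c$. Near $\operatorname{supp}\vartheta$, let $D_t\xi=0$, with $\nabla\xi$ within $c$ of a rotation and $N\xi$ well defined modulo $\mathbb Z^3$. Assume there, for some functions $\bar\vartheta$ and $l\gtrsim1/N$ and for $k\le2$, that
\[
l^k|\nabla^k\vartheta|+|D_t\vartheta|\lesssim\bar\vartheta,\qquad l^k|\nabla^k\tilde R|+l^k|\nabla^{k+1}\xi|+|D_t\tilde R|+|\nabla v|\lesssim1 .
\]
Then there are $w$ and $G$ supported in $\operatorname{supp}\vartheta$, with $w$ a curl, such that
\[
\NN(u+w)=\NN(u)+\PP\Div(G-\vartheta^2\tilde R),\qquad|G|\lesssim\bar\vartheta\Big(\nu N+\frac1N+\frac{\bar\vartheta}{Nl}+|u-v|\Big).
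\]
\end{lemma}

\begin{proposition}\label{prop:transfer}
Let $S$ be large in terms of $f$ and $\|u\|$, and let $c$ be any small absolute constant. There is a path on $[0,c/S]$ of cost $\lesssim E(u,S)$ which equals the solution with datum $u$ near $t=0$, and the solution with datum $u^S$ near $t=c/S$.
\end{proposition}

\begin{proof}
We first switch, during $(c/2S,c/S)$, from the solution $a+z$ with datum $u^{2S}$ to the solution $a$ with datum $u^S$. Normalize $S=1$ and write $\lambda=\lambda_S$. Put $q_j=1_{\lambda_{2S}<r_j\le\lambda}u_j$ and $g=\sum r_j^{2/3}|q_j|\lesssim\lambda^{5/3}$. By \eqref{onescale}, $Z_0=\sum\RR\Delta_jq_j$ is $O_\lambda(\lambda^{1/3}g^\sharp)$. So Lemmas \ref{lem:diff} a) and \ref{lem:pot} apply. If $\chi(t)$ decreases from $1$ to $0$ inside $(c/2,c)$, then $U=a+\chi z$ satisfies
\[
\NN(U)=\PP\Div R,\qquad R=\chi'Z+(\chi^2-\chi)z\otimes z=O_\lambda(\lambda^{1/3}g^\sharp),\qquad|D_tR|\lesssim\lambda^2 .
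\]
Let $\tilde\lambda\approx\lambda$ be a transported smooth version of $\lambda$. Let $\psi,\psi_1$ be cutoffs in $\tilde\lambda$, supported in $\{\lambda>1\}$ and equal to $1$ for $\lambda\ge C$, with $\psi_1=1$ on $\operatorname{supp}\psi$. Apply Lemma \ref{lem:mikado} with $u=v=U$, the inverse flow $\xi$, $N\approx1$, $l=\lambda$, $\vartheta=C\tilde\lambda\psi_1$ times a cutoff in time, and $\vartheta^2\tilde R=\psi R$. The remaining stress is $G+(1-\psi)R$, with $|G|\lesssim\lambda1_{\lambda>1}$. Since $g^\sharp\lesssim(\lf)^{5/3}+(g1_{\lambda=1})^\sharp$, the cost is $\lesssim\int(\lf)^2+\|g1_{\lambda=1}\|^2$. In the original variables this is at most a constant times
\[
\textstyle\sum_Ie_I\min\{s_I/S,S/s_I\}^2+\sum_{S\le r_I^{-2}<2S}e_I .
\]
Perform these switches for $2^iS$, $i=i_0-1,\dots,0$, one after another. The bounds sum to $\lesssim E(u,S)$. For very large $S'=2^{i_0}S$ we have $\lambda_{S'}=S'^{-1/2}$, so $u-u^{S'}=O(S'^{-\infty})$ in every $C^k$. The first switch, from $u$ to $u^{S'}$, is then made by plain interpolation at negligible cost.
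\end{proof}

\section{Realizing a Stress by Jets}

We show that a stress can be supplied almost for free when its own work provides the necessary energy.

Normalize $S=1$. Let $\bar a$ be an Euler solution of type $(1,\lambda)$ on $[0,T]$, with $\lambda\ge1$, whose flow satisfies $|\nabla\Phi-\Id|\le10^{-2}$. Sets and functions defined at time $0$ are transported by $\Phi$.

For a large $J$ put $D(x)=\sup_y(J\lambda(y)-|x-y|/100)$. Then $J\lambda\le D\lesssim_J\lambda$ by \eqref{weight}. We assume that $D$ is small compared with the torus. Partition the torus into the maximal cubes $Q$ of a shifted dyadic grid whose side is at most $\inf_QD$. Neighbouring cubes have comparable sides. Let $Q^*,Q^\circ,Q^{\circ\circ}$ be the dilates of $Q$ by $1+2J^{-1/2}$, $1-10J^{-1/2}$ and $1-20J^{-1/2}$. Take a partition of unity $\varphi_Q=O_\lambda(1)$, with $\varphi_Q$ supported in $(1+J^{-1/2})Q$ and equal to $1$ on $Q^\circ$. Given $\lambda_*$, call $Q$ \emph{large} if $\lambda\ge\lambda_*$ on $Q$, and \emph{small} otherwise. Put
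\[
\textstyle g_Q=\lambda^{5/3}1_Q,\quad m_Q=\int_Q\lambda^2,\quad g_*=\sum_{\rm large}g_Q,\quad m_*=\sum_{\rm large}m_Q .
\]

\begin{proposition}\label{prop:jets}
There are absolute constants $c_*,C_*>0$ with the following property. Let $U$ be a path on $[t_*,T]$ with $|(U-\bar a)_j|\lesssim W_j[\lambda^{5/3}]$ and $\NN(U)=-\PP\Div R$, where $R=O_\lambda(\lambda^2)$ is symmetric. Suppose that for each large $Q$ there is a function $e_Q(t)\approx|Q|^{5/3}$ with
\begin{equation}\label{budget}
e_Q'=-\int\varphi_QR:\nabla U,\qquad\int\varphi_Q|R|\le c_*e_Q .
\end{equation}
Let $\eta>0$, and let $\lambda_*$ be large in terms of $\eta,J,T$ and the constants in these hypotheses. Then there are $z$ and $R^\natural$ with $z(t_*)=0$ and $\NN(U+z)=-\PP\Div(R+R^\natural)$, such that:
\begin{enumerate}[a)]
\item $|z_j|\le\eta W_j[g_*]$;
\item $\|R^\natural(t)\|_{L^1}\lesssim m_*$, and $|\iint R^\natural:\nabla A|\lesssim\eta m_*$ for divergence-free $A$ with $\nabla A,(\partial_t+\bar a\cdot\nabla)\nabla A=O_\lambda(1)$, with constants independent of $\eta$;
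\item some path from $U(t_*)$ to $(U+z)(T)$ has cost at most
\[
C_*\sum_{\rm large}e_Q(t_*)+\eta m_*+C_*\iint\Big|\sum_{\rm small}\varphi_QR\Big|^2 .
\]
\end{enumerate}
\end{proposition}

The key is a lemma on interpenetrating streams. Fix finitely many disjoint periodic circular cylinders $C_i\subset\T^3$, with primitive integer directions $k_i$. We take them so thin that their complement is connected and contains three further cylinders with independent directions.

Let $U$ be divergence free on a bounded space-time set $\mathcal D$, whose time slices are uniformly bi-Lipschitz to balls. Let $D_t=\partial_t+U\cdot\nabla$ and $D_t\xi=0$, with $\nabla\xi$ within $\epsilon\le c$ of a rotation. A \emph{stream} consists of a volume fraction $0<\phi_i(t,x)<|C_i|/2$ and a velocity $b_i=\mathsf b_in_i$. Here $n_i$ is the unit vector along $(\nabla\xi)^{-1}k_i$, and $\mathsf b_i$ has compact support in $\mathcal D$. Assume $\sum\phi_ib_i=0$, and put
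\begin{gather*}
\textstyle\Sigma=\sum_i\phi_ib_i\otimes b_i,\qquad q_i=D_t\phi_i+\Div(\phi_ib_i),\\
\alpha_i=n_i\cdot(D_tb_i+b_i\cdot\nabla U+b_i\cdot\nabla b_i-\Div\Sigma).
\end{gather*}
We assume that $U,\xi,\phi_i,b_i,D_t\phi_i,D_tb_i$ are Lipschitz in time with values in $C^k$.

\begin{lemma}\label{lem:cell}
Let $\gamma_i(t)>0$ be smooth. For $\nu>0$ there are $w,G,p$ supported in $\mathcal D$, with $w$ a curl, such that
\[
\partial_tw+\Div(U\otimes w+w\otimes U+w\otimes w-\Sigma)-\nu\Delta w=\Div G+\nabla p
\]
and, with an absolute constant,
\begin{equation}\label{cell}
\frac1\nu\iint|G|^2\lesssim\sum_i\iint\frac{\phi_i}{\gamma_i}\Big[(\alpha_i+\gamma_i\mathsf b_i)^2+\epsilon^2\gamma_i^2\mathsf b_i^2+\frac{q_i^2\mathsf b_i^2}{\phi_i^2}\Big]+o(1).
\end{equation}
The term $o(1)$ tends to $0$ with $\nu$, uniformly when finitely many norms of the data and of $1/\phi_i$, $1/\gamma_i$ stay bounded.
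\end{lemma}

Forces transverse to a stream do not appear in \eqref{cell}. A drag $\alpha_i=-\gamma_i\mathsf b_i$ is almost free as well.

\begin{proof}
Fix a small $\delta$ and put $h=(\nu/\delta)^{1/2}$. We use functions of $(t,x,y)$, $y\in\T^3$, evaluated at $y=\xi/h$. Then $\nabla=\nabla_x+h^{-1}\hat\nabla$, where $\hat\nabla=\nabla\xi^T\nabla_y$. Brackets denote means in $y$.

\emph{Profile.} In $C_i$ let $y^\perp$ be the displacement from the axis. Let $\omega=\pi|k_i||y^\perp|^2$, the volume of the coaxial cylinder through $y$. Choose a smooth $\Psi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $0\le\Psi'\le2$ and $\Psi'=1+O(\delta)$ on $[\delta,1-\delta]$. Put
\[
\theta_i=c_i\Psi\Big(\frac{\phi_i'-\omega}{\delta\mu_i}\Big),\qquad\mu_i=\frac{4\pi|k_i|}{\gamma_i},\qquad W=\sum_i\theta_ib_i .
\]
The numbers $c_i=1+O(\delta)$ and $\phi_i'=\phi_i+O(\delta)$ are fixed by $\langle\theta_i\rangle=\langle\theta_i^2\rangle=\phi_i$. So $\langle W\rangle=0$ and $\langle W\otimes W\rangle=\Sigma$. The cell consists of \emph{tubes} $\{\theta_i=c_i\}$, \emph{layers} of volume $\delta\mu_i$ around them, and the \emph{exterior}.

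In the exterior, any smooth compactly supported function of zero mean is the $\hat\nabla$-divergence of a smooth compactly supported field, by Bogovski\u\i's formula. The mean of that field can be prescribed by adding flows along the three extra cylinders. The same holds for vector fields and symmetric matrices. Indeed, solve row by row with a symmetric mean. The divergence of the skew part is then $\curl\psi$ with $\langle\psi\rangle=0$. Writing $\psi_k=\partial_lB_{kl}$, we have $(\curl\psi)_i=\partial_l(\varepsilon_{ijk}\partial_jB_{kl}+\varepsilon_{ljk}\partial_jB_{ki})$, the divergence of a symmetric matrix. A partition of unity in $(t,x)$ makes these linear solution operators depend smoothly on the parameters.

Choose $W^1$ of zero mean with $\hat\nabla\cdot W^1=-\Div_xW$. In the $i$-th tube and layer we take it to be $(\nabla\xi)^{-1}$ applied to the radial field whose flux through the cylinder $\omega$ is $-\Div_x(b_i\int_0^\omega\theta_i)$. We extend it to the exterior as above. There are potentials $A,A'$ of zero mean such that
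\[
w^0=\curl(hA+h^2A')=W+hW^1+O(h^2).
\]
A profile of zero mean is the divergence of an $O(h)$ field, up to an $O(h)$ profile of zero mean. Hence the left side of the equation, evaluated at $w^0$, equals
\[
F-\Div\Sigma-\delta\hat\Delta W+h\Div\langle W\otimes W^1+W^1\otimes W\rangle+\Div O(h^2),
\]
where $F=D_tW+W\cdot\nabla U+W\cdot\nabla_xW+W^1\cdot\hat\nabla W$ and $\langle F\rangle=\Div\Sigma$. We used $W\cdot\hat\nabla W=W\cdot\hat\nabla W^1=0$. The final $O(h^2)$ remainder has zero integral, and is written as a divergence on the slices of $\mathcal D$.

\emph{The cell force.} We drop the index $i$. In the exterior $F=0$. In a tube, $F-\Div\Sigma=\alpha n+F^\perp+O(\delta)$, where $F^\perp\perp n$ does not depend on $y$. So $F^\perp=\hat\nabla p_0$ for a linear function $p_0$ of $y^\perp$. In a layer, $\nabla_x\int_0^\omega\theta=(1-\theta)\nabla\phi+O(\delta)$, and therefore
\[
F=\frac{\Psi'}{\delta\mu}\Big(D_t\phi+\theta b\cdot\nabla\phi+\Div_x\Big(b\int_0^\omega\theta\Big)\Big)b+O(1)=\frac{\Psi'}{\delta\mu}\,qb+O(1).
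\]
Let $Y=\big(\alpha\omega+q\mathsf b(1-\Psi)\big)(\nabla\xi)^{-1}y^\perp/(2\omega)$. Cut off $Y$ and $p_0$ in the outer part of the cylinder. Put $B=\sum_i\big(n\otimes(Y-\delta\mathsf b\hat\nabla\theta)+\text{transpose}\big)$. Then
\[
F-\Div\Sigma-\delta\hat\Delta W=\hat\nabla\cdot B+\hat\nabla p_0+F',
\]
where $F'$ is bounded, has zero mean, and is $O(\delta)$ in the tubes. Thus $F'$ differs by $O(\delta^{5/6})$ in $L^{6/5}$ from a field of zero mean with compact support in the exterior. The difference has an antidivergence of size $O(\delta^{5/6})$ in $L^2$.

Cutting $B$ off at distance $\delta^2$ from the layers, we can write the right side as $\hat\nabla\cdot(G_0+R_c)+\hat\nabla p_0$. Here $G_0$ and $R_c$ are symmetric, and $R_c$ vanishes near the layers and is invariant along the axis in each tube. We can also require $\langle G_0+R_c\rangle=\langle W\otimes W^1+W^1\otimes W\rangle$. In a layer $-\delta\nabla_y\theta=c_i\Psi'\gamma y^\perp/2$. So, outside a fraction $O(\delta)$ of the layer,
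\[
|B|\lesssim\phi^{1/2}\big(|\alpha+\gamma\mathsf b|+\epsilon\gamma|\mathsf b|+|q\mathsf b|/\phi\big)+O(\delta).
\]
The layer has volume $\approx\delta/\gamma$. Hence $\delta^{-1}\langle|G_0|^2\rangle$ is bounded by the integrand of \eqref{cell}, up to an error that vanishes with $\delta$. Modulo gradients, the residual stress is now $hG_0+hR_c+O(h^2)$, and $h^2/\nu=1/\delta$.

\emph{Removing $R_c$.} Cover the support in $(t,x)$, up to a set of arbitrarily small measure, by small disjoint boxes. In each box apply Lemma \ref{lem:mikado} separately in each tube, with $v=U+c_ib_i$, and in the exterior, with $v=U$. Use a chart transported by $v$, $l=h$ and $N=h^{-5/4}$. Take $\vartheta$ equal to $Ch^{1/2}$ times a cutoff in $(t,x,y)$, axially invariant in the tubes. By axial invariance, the derivatives along $v$ of this cutoff and of $R_c$ are $O(1)$. Also $U+w^0-v=O(h)$ on the support. So $hR_c$ is replaced by $O(h^{5/4})$ in the boxes. Let $\nu\to0$, then let the uncovered measure and $\delta$ tend to $0$.
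\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jets}]
For a large cube we use the frame moving with the image of its centre, and rescale its side to $1$ without rescaling time. The viscosity becomes $\nu\lesssim\lambda_*^{-2}$. Energies and the cost $\nu^{-1}\iint|G|^2$ are measured in units of $|Q|^{5/3}\approx m_Q$. By \eqref{A1} and \eqref{A2} in the Appendix, the derivatives of $\nabla\bar a$ and $U-\bar a$ along $\bar a$ are $O_\lambda(1)$ and $O_\lambda(\lambda)$. So $U$ is Lipschitz in time with values in $C^k$ in this frame. The same will hold for its perturbations. A fixed ball about the origin, the \emph{core}, meets no other $Q^*$. All bounds below are uniform in $Q$.

\emph{Step 1: stability.} Suppose we add to $R$ a stress which, in the frame of each large cube, equals $\partial_tY_Q$ modulo multiples of $\Id$. Let $Y_Q$ be supported in $2Q$, with $Y_Q(t_*)=0$ and $\|Y_Q\|_{C^k}\le\eta'$. We claim that, for small $\eta'$, the new equation has a solution $U+z$ with $|z_j|\lesssim\eta'W_j[g_*]$.

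In the original variables the added stress is $(\partial_t+\bar a\cdot\nabla)Y+Y'$, where $Y,Y'=O_\lambda(\eta'\lambda^2)$ are supported near the large cubes. Put $y=\PP\Div Y$. Then $z+y$ solves the equation of Lemma \ref{lem:diff} with $v=U+z$, $v'=U$ and
\[
F=\PP(v\cdot\nabla y+y\cdot\nabla U)-\Delta y-\PP\Div(\bar a\cdot\nabla Y+Y').
\]
By \eqref{A1}, \eqref{A2} and the same commutator bound for $\Delta_j\PP\Div$, we have $F_j=(v-\bar a)\cdot\nabla y_j+O(\eta'W_j[g_*])=O(\eta'W_j[g_*])$. As long as $|z_j|\le W_j[g_*]$, the field $v$ is of type $(1,\lambda)$ and order $m-1$. Lemma \ref{lem:diff} b) and continuity prove the claim.

\emph{Step 2: tours.} Let $\Gamma(s)$ be a unit-speed curve with tangent $\tau$ and parallel normal frame $N_1,N_2$. Use the tube coordinates $x=\Gamma(s)+y_1N_1+y_2N_2$. The curves $y=\text{const}$ have tangent $\tau$ and arclength $s-\Xi(s)\cdot y$, where $\Xi_i'=\Gamma''\cdot N_i$. Let $\beta(\sigma,y)\ge0$ be a smooth bump of integral $1$, radial in $y$ and supported in $|\sigma|,|y|\le\ell$. For a closed curve, let $\mathsf T_\Gamma(x)$ be the average over $s_0$ of $\beta(s-\Xi\cdot y-s_0,y)\,\tau\otimes\tau$. It does not depend on the additive constant in $\Xi$.

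Let $\mathsf T=\varpi\Id+\bar R$ be smooth and supported well inside $Q^*$, with $|\bar R|\le c\varpi$ and $\int\operatorname{tr}\mathsf T=1$. Given $\eta_1>0$ and any small $\ell$, we claim that there is a closed curve, a \emph{tour}, with $\|\mathsf T_\Gamma-\mathsf T\|_{C^k}\le\eta_1$. It starts and ends on a fixed straight segment in the core, with $\Xi=0$. It stays in $Q^*$, and in the core if $\mathsf T$ is supported there. Its derivatives and $\Xi$ are bounded in terms of $\eta_1$, independently of $\ell$.

To see this, take a small plane loop with a straight piece. One turn changes $\Xi$ by a vector of length $2\pi$, whose direction is determined by the plane. The loop followed by its mirror image is a figure eight, which leaves $\Xi$ unchanged. The means $P_i$ of $\tau\otimes\tau$ over finitely many rotated figure eights generate a cone with $\Id$ in its interior. So $\mathsf T=\sum c_i(x)P_i$ with smooth $c_i\ge0$. Averaging the translates of the figure eights against $c_i$ gives a mollification of $\mathsf T$, which is close to $\mathsf T$ if the loop is small. For fixed $\ell$, replace this average by a Riemann sum with rational weights. Join the chosen translates by arcs of bounded geometry, and after each arc insert boundedly many loops that bring $\Xi$ back to $0$. Finally, run through each figure eight a large number of times, in proportion to its weight. The connecting pieces then become negligible.

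\emph{Step 3: the schedule.} Colour the cubes with an absolute number $n_0$ of colours, so that the $Q^*$ of one colour are disjoint. Divide $[t_*,T]$ into intervals of length $\approx\eta_1$, and each interval into $n_0$ slots. In the middle half of its own slot, $Q$ uses a tour for which $\bar R$ is $n_0/e_Q$ times the traceless part of the mean of $\varphi_QR$ over the interval. A suitable $\varpi$ exists by \eqref{budget}, if $c_*$ is small. At all other times, and throughout the first interval and the last two, $Q$ uses a tour in the core with $\bar R=0$. Tours of different cubes never meet.

Let $\chi(t)$ rise from $0$ to $1$ inside the first interval and return to $0$ inside the last. Let $\gamma_d\ge0$ be smooth and supported in the last but one, with $\int\gamma_d=\log(1/\eta_1)$. Let $[\cdot]$ be the mean along the scheduled tour, and define
\[
\bar v(t_*)^2=2e_Q(t_*),\qquad(\log\bar v)'=-[\tau\otimes\tau:\nabla U]-\gamma_d .
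\]
Integrating over each interval and using \eqref{budget}, we get $\bar v^2=2e_Q+O(\eta_1)$ before the last two intervals. Hence $\chi^2\bar v^2\mathsf T_\Gamma-\varphi_QR$ has a time primitive of size $O(\eta_1)$, modulo multiples of $\Id$. Let $U'$ be the path given by Step 1 when $\varphi_QR$ is replaced by $\chi^2\bar v^2\mathsf T_\Gamma$ in every large cube. Then $U'=U+O(\eta_1)$.

\emph{Step 4: a fast jet.} Let $\kappa\to0$, with all earlier choices fixed. In the formulas below, $U'$ and $[\cdot]$ are mollified in time at the scale $\kappa^2$. Move along the tours by
\[
\dot s_0=V=v/\kappa,\qquad(\log v)'=\Gamma''(s_0)\cdot U'(t,\Gamma(s_0))+[\tau\otimes\tau:\nabla(U'-U)]-\gamma_d ,
\]
with $v(t_*)=\bar v(t_*)$. Whenever a tour is completed, start the one that is currently scheduled. A tour takes time $O(\kappa)$, and $[\Gamma''\cdot U']=-[\tau\otimes\tau:\nabla U']$. So $v=\bar v+O(\kappa)$.

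Put $\sigma=s-\Xi\cdot y-s_0(t)$, and work in $\{|\sigma|,|y|<5\ell\}$. For a chart $\xi=(\xi_1,\xi')$ close to $(s,y)$, let $\sigma_\xi=\xi_1-\Xi(\xi_1)\cdot\xi'-s_0$ and $\jmath=\det\nabla(\sigma_\xi,\xi')$. Define $n$ by $n\cdot\nabla\xi'=0$ and $n\cdot\nabla\sigma_\xi=1$. Set
\[
R[\xi]=\chi^2v^2\jmath\,\beta(\sigma_\xi,\xi')\,n\otimes n,\qquad\xi^0=(s,y)+\frac\sigma VU'\cdot\nabla(s,y).
\]
Then $R[\xi^0]-\chi^2\bar v^2\mathsf T_\Gamma$ has a time primitive of size $O(\kappa)$. Let $R^\natural=\sum_{\rm large}(R[\xi^0]-\varphi_QR)$. Step 1, applied around $U'$, gives the corresponding path $\tilde U=U+z=U'+O(\kappa)$. This proves a). Integrating by parts in time gives b).

Now let $D_t=\partial_t+\tilde U\cdot\nabla$. Since $D_t(\sigma/V)=-1+O(\kappa)$, we have $D_t\xi^0=O(\kappa)$. A particle crosses the region in time $O(\kappa)$. Cut off $D_t\xi^0$ to $\{|\sigma|,|y|<4\ell\}$, integrate it along trajectories from their entry, and subtract the result from $\xi^0$. This gives $\xi=\xi^0+O(\kappa^2)$ with $D_t\xi=0$ on $\mathcal D=\{|\sigma|,|y|<3\ell\}$. Moreover $\nabla\xi$ is within $\epsilon=C(\eta_1)\ell$ of a rotation.

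We apply Lemma \ref{lem:cell} to $\tilde U$ and $\xi$. The main stream is
\[
\phi_0=\kappa^2\jmath\,\big(\chi^2\beta(\sigma_\xi,\xi')+\kappa^4\big),\qquad b_0=\chi_0Vn,
\]
where $\chi_0(t,\sigma,y)$ is a cutoff equal to $1$ near the support of $\chi^2\beta$. A parallel stream with constant $\phi_1$ and $b_1=-\phi_0b_0/\phi_1$ restores zero mean. The stress of these two streams differs from $R[\xi^0]$ by $O(\kappa^2)$, and $D_t$ of the difference is $O(\kappa)$. As in Lemma \ref{lem:mikado}, we supply the difference, modulo multiples of $\Id$, by pairs of opposite streams with constant volume fractions. For $i\ge1$ we have $\mathsf b_i,q_i=O(\kappa)$ and $\alpha_i=O(1)$. With $\gamma_i=1/\kappa$, these streams contribute $O(\kappa)$ to \eqref{cell}. Where $\chi_0\ne1$ we have $\phi_0=O(\kappa^6)$, and the main stream contributes $O(\kappa^2)$.

Where $\chi_0=1$, we use $D_t\jmath=\Div(\jmath n)=0$ and $D_tn=n\cdot\nabla\tilde U$. The first two identities give $q_0=2\chi\chi'\kappa^2\jmath\beta$. The formula for $\xi^0$ gives, in $C^1$,
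\[
|n|^2=1-\frac2V\big(\tau\cdot U'+\sigma\,\tau\otimes\tau:\nabla U'\big)+O(\kappa^2).
\]
Therefore
\begin{align*}
\frac{\alpha_0}{\mathsf b_0}&=\frac{V'}V+2\tau\otimes\tau:\nabla U'+\frac V2n\cdot\nabla|n|^2+O(\kappa)\\
&=\frac{V'}V-\Gamma''\cdot U'+O(\epsilon)+O(\kappa)=-\gamma_d+O(\eta_1),
\end{align*}
if first $\ell$ and then $\kappa$ are small. Take $\gamma_0=\eta_1+\gamma_d+\gamma_c$. Here $\gamma_c\ge0$ is supported in the first and last intervals, is at least $1/\eta_1$ on $\operatorname{supp}\chi'$, and has $\int\gamma_c\lesssim1$. The right side of \eqref{cell} is then bounded by an absolute constant times
\[
\int v^2\Big(\gamma_c+\frac{\chi'^2}{\gamma_0}\Big)dt+O(\eta_1)\lesssim e_Q(t_*)+O(\eta_1),
\]
because $v=O(\eta_1)$ on the last interval. Here we take $\lambda_*$ so large that the term $o(1)$ is negligible. The fields $w,G$ of different cubes have disjoint supports and vanish near $t_*$ and $T$. The path $\tilde U+\sum w$ has the residual stress $\sum G-\sum_{\rm small}\varphi_QR$. This proves c).
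\end{proof}

\section{Dissipating the Fast Part}

The final path is a concatenation of steps. We keep track of energy along a second path, which has the same endpoints after an initial jump but contains no Mikado waves or jets.

\begin{definition}\label{def:step}
Let $E=E(u,S)$. A \emph{step of level $S$} from $u$ to $u^+$ consists of a path from $u$ to $u^+$, of duration $T\in[c/S,C/S]$, and a \emph{shadow} path $U$ with $U(T)=u^+$ and $\NN(U)=-\PP\Div R$. Its \emph{loss} is
\[
\loss=\tfrac12\big(\|u\|^2-\|U(0)\|^2\big)-\iint R:\nabla U .
\]
We require $\loss\ge0$, $\|U(0)\|\le\|u\|$, and:
\begin{enumerate}[(S1)]
\item $\|R(t)\|_{L^1}\le CE$ and $\|\nabla U\|_\infty\le CS$;
\item $|\langle u-U(0),A\rangle|\le CS^{-1}(E\|\nabla A\|_\infty+E^{1/2}\|\nabla^2A\|)$ for all smooth $A\in H$;
\item $\QQ(u^+)\le C(S^2E+1)$;
\item $\sum_Ie_I\min\{1,r_I^{-2}/S\}\le C(\loss+\int\|\nabla U\|^2dt+T)$.
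\end{enumerate}
\end{definition}

Proposition \ref{prop:transfer} gives a \emph{plain step} of cost $\lesssim E$. Its shadow is the solution with datum $u^S$. Indeed $\loss\ge\frac12\|u-u^S\|^2$ by \eqref{drop}, and (S1)--(S4) follow from Lemmas \ref{lem:local} and \ref{lem:trunc}.

\begin{proposition}\label{prop:harvest}
For every large dyadic $L$ there is $\Lambda$ with the following property. Let $S$ be large in terms of $L$, $f$ and a bound for $\|u\|$. Suppose that $E=E(u,S)$ satisfies
\begin{equation}\label{peak}
E\ge\Lambda\Theta(u,S),\qquad E(u,S')\le(S/S')^{3/2}E\quad\text{for all }S'\le S .
\end{equation}
Then there is a step of level $S$ with
\[
\loss\gtrsim E,\qquad\text{cost}\lesssim E(u,LS)+L^{-1/2}E .
\]
These two constants are absolute. The constant in Definition \ref{def:step} depends only on $L$ and $f$.
\end{proposition}

\begin{proof}
Normalize $S=1$. The rescaled force is as small as we wish. After $L$ we choose, in this order, a large $M$, a small $\varepsilon_0$, a large $J$, a small $\eta$, a large $\lambda_*$ and a large $\Lambda$. The symbol $\lesssim$ carries absolute constants, and $\lesssim_*$ allows dependence on $L,M,\varepsilon_0$. We write $o(E)$ for quantities that the later choices make an arbitrarily small multiple of $E$.

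\emph{Step 1: decomposition.} Let $\lambda=\lambda_{1/M}$, $\lf=\lf_{1/M}$, $T=cM$ and $t_*=c/L$. Then $\lambda_L\le\lambda\lesssim_*\lambda_L$ and $\int(\lf)^2\le C(M)E$. Let $a$ and $\bar a$ be the solution and the Euler solution with datum $u^{1/M}$. Form the cubes of Section 5. By averaging over shifts of the grid, we may assume
\begin{equation}\label{strips}
\textstyle\sum_Q\int_{Q\setminus Q^{\circ\circ}}(\lf)^2\lesssim_*J^{-1/2}E .
\end{equation}
On $Q^*$ we have $\lambda=\lf$ if $Q$ is large, and $\lambda\le\lambda^*:=C(J)\lambda_*$ if $Q$ is small. We claim that
\begin{equation}\label{lowRe}
E^{-1}\int\min\{\lf,\lambda^*\}^2\to0\quad\text{as }\Lambda\to\infty .
\end{equation}
Split the cubes $I$ in the definition of $\rho_{1/M}$ according to whether $r_I\min\{1,Ms_I\}^2\ge K$. By the weak-type maximal inequality, those for which this holds contribute $\lesssim_*(\lambda^*/K)^{1/4}E$. Each of the others has $s_I\le1/K$ or $r_I\le K^3$. The first kind contributes $\lesssim_*K^{-2}E(u,1/K)\le K^{-1/2}E$, and the second at most $C(K,M)\Theta$. Taking $K$ large proves \eqref{lowRe}.

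For each cube put $b_Q(0)=\sum\PP\Delta_j(1_Q1_{\lambda_L<r_j\le\lambda}u_j)$, so that $u^L=u^{1/M}+\sum b_Q(0)$. For large $Q$, the field $v_Q(0)=u^{1/M}+b_Q(0)$ is of type $(L,\lambda_L)$. Also $|b_Q(0)_j|\lesssim_*W_j[g_Q]$ and $\|b_Q(0)\|^2\lesssim_*m_Q$. Let $E_Q$ be the sum of $e_I(u^L)$ over those $I\subset Q^\circ$ with $s_I(u^L)\ge1/6$. Then
\begin{equation}\label{EQ}
\textstyle\sum_{\rm large}E_Q+\|u-u^L\|^2\approx E .
\end{equation}
The upper bound follows from \eqref{removed}. For the lower bound, the cubes with $s_I\vee r_I^{-2}<1/4$ contribute at most $E(u,1/4)/16\le E/2$ to $E$. Those with $r_I^{-2}\ge1/4$ contribute at most $8\Theta$. So the cubes with $s_I(u)\ge1/4$ carry energy at least $E/3$. Each of them has $s_I(u^L)\ge\frac23s_I(u)$ or $s_I(u-u^L)\ge\frac13s_I(u)$. If $s_I(u^L)\ge1/6$, the type of $u^L$ gives $r_I\approx_*\lambda$ on $I$ and $e_I(u^L)\lesssim_*\int_I\lambda^2$. Hence such cubes not counted in any $E_Q$ carry energy $o(E)$, by \eqref{strips}, \eqref{lowRe} and $\Theta=o(E)$. This proves \eqref{EQ}. For the counted cubes, $s_I(u^L-v_Q(0))\lesssim_*J^{-1/4}$, so $s_I(v_Q(0))\ge s_I(u^L)/2\ge1/12$.

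\emph{Step 2: a damped Euler flow for each large cube.} We solve for $v=v_Q$ and three scalars $s,y,e$. Here $s$ will bound the rates of $v$, and $e$ is the energy available to the jet. Put
\[
X_j=v_j\Big(1-\frac{c_0sr_j}{|v_j|}\Big)_+,\qquad n=\sum_jr_j\|X_j\|_{L^1},\qquad\omega=C_1s\log\Big(2+\frac{Le^{C_0y}}s\Big).
\]
The system is
\begin{gather*}
\partial_tv+\PP\Div(v\otimes v+R_Q)=f,\qquad R_Q=\mu\sum_j\RR\Delta_jX_j,\qquad\mu=\frac{c_1\chi(t,s)\,e}{n+\kappa_1e},\\
e'=p_Q:=\mu\sum_j\int X_j\cdot v_j,\qquad s'=(\omega-\mu/2)s,\qquad y'=\omega+\mu,
\end{gather*}
with $s(0)=C_1L$, $y(0)=0$ and $e(0)=L^{-1/2}E_Q+\varepsilon_0m_Q$. (In $e^{C_0y}$ and $e^{-y}$ the letter $e$ is the exponential.) The cutoff $\chi$ vanishes if $t\le2t_*$ or $s\le s_f$, and equals $1$ if $t\ge3t_*$ and $s\ge2s_f$. We take $s_f=C_2/M$, with $C_2$ so large that $|\bar a_j|\le c_0s_fr_j/2$. The constants $c_i,C_i$ are absolute, and $\kappa_1>0$ is chosen below. Note that
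\[
s\ge s_f,\qquad\|R_Q\|_{L^1}\lesssim\mu n\le c_1e,\qquad p_Q=-\int R_Q:\nabla v\ge c_0s\mu n .
\]
Only finitely many $X_j$ are nonzero. So the damping is smoothing and locally Lipschitz, and a smooth solution exists as long as $\nabla v$ and the scalars stay bounded.

Let $\Phi^v$ be the flow of $v$, and put $\lambda^t=e^{-y}\big(L^{-1/2}\vee(\MM(\rho_L\circ(\Phi^v_t)^{-1})^{7/4})^{4/7}\big)$. We claim that
\begin{equation}\label{BKM}
\|v_j\|_\infty\le sr_j,\qquad\|\nabla v\|_\infty\lesssim\omega/C_1,\qquad v\text{ is of type }(Le^{C_0y},\lambda^t).
\end{equation}
We argue by continuity. The function $\lambda^t$ is $1$-Lipschitz, so it is a weight with absolute constants, as in Lemma \ref{lem:trunc}. While $y$ increases by $1$, it stays comparable with its own transport. By \eqref{A3} and \eqref{A4}, the constant in the type grows by an absolute factor during that time. This gives the third claim. Summing over $j$ the smaller of the two bounds for $v_j$ gives the second. For small $c_0$ we have $|\Delta_j\sum_k\PP\Delta_k(v_k-X_k)|\le sr_j/2$. So \eqref{A3} gives $|(\partial_t+v\cdot\nabla+\mu)v_j|<(\omega+\mu/2)sr_j=(s'+\mu s)r_j$ if $C_1$ is large. This gives the first claim.

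Since $y=3\int\omega+2\log(s(0)/s)$, Gronwall's lemma yields
\begin{equation}\label{ybound}
y(t)\lesssim\Big(1+\log_+\frac L{\min_{[0,t]}s}\Big)\exp\Big(C\int_0^ts\Big).
\end{equation}
On $[0,3t_*]$ we have $s\lesssim L$. When $\chi=1$ we have $e'/e\ge c_0s(c_1-\kappa_1\mu)$. As $s_fT\lesssim1$, it follows that
\begin{equation}\label{sbound}
\int_0^ts\lesssim1+\log\frac{e(t)}{e(0)}+\kappa_1\int_0^ts\mu .
\end{equation}
Finally, $b_Q=v-\bar a$ satisfies $\frac d{dt}\|b_Q\|^2\le CM^{-1}\|b_Q\|^2-p_Q$, by the choice of $s_f$. So $e\lesssim_*m_Q\lesssim_*e(0)$. As long as $\kappa_1\int s\mu\le1$, these three bounds give $y+s+\int\mu\lesssim_*1$. For small $\kappa_1$, depending only on $L,M,\varepsilon_0$, that condition therefore persists. Hence $v_Q$ exists on $[0,T]$, with $y+s+\mu\lesssim_*1$.

\emph{Step 3: the damping collects energy.} We claim that, for large $M$,
\begin{equation}\label{gain}
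E_Q\lesssim e(T)=e(0)+\int_0^Tp_Q .
\end{equation}
We may assume $e(T)\le E_Q$. Then \eqref{sbound} gives $\int_0^Ts\le C(L)$, independently of $M$ and $\varepsilon_0$. Fix a small $\delta=\delta(L)$. If $M$ is large, there is a first time $t_1\le T$ at which $s(t_1)=\delta/((t_1+2)\log(t_1+2))$, because this function is not integrable. By \eqref{ybound}, $(t_1+2)\omega(t_1)\le C(L)\delta\log(1/\delta)$, which is small.

Solve the Euler equations backward from $v(t_1)$, and call the result $v'$. The bounds \eqref{BKM} hold for $v'$, with $\mu=0$ and with $s,y$ continued in reversed time. Then $|\omega'|\lesssim\omega^2$. So $v'$ exists on $[0,t_1]$, with $\int\|\nabla v'\|_\infty\le1$ and $\|v_j'\|_\infty\le r_j/24$. The energy estimate for $v-v'$, run backward from $t_1$, gives
\[
\|v(0)-v'(0)\|^2\lesssim\int_0^{t_1}\big(p_Q+\|\nabla v'\|_\infty\|R_Q\|_{L^1}\big)\lesssim e(t_1).
\]
On the cubes counted in $E_Q$, the rate of $v(0)$ is at least twice that of $v'(0)$. So the left side is $\gtrsim E_Q$, and \eqref{gain} follows. We now choose $\varepsilon_0$ so that $\varepsilon_0m_*\le L^{-1/2}E$. Writing $e_Q$ for $e$, we have $\sum e_Q(0)\lesssim L^{-1/2}E$.

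\emph{Step 4: superposition.} Since $|X_j|\le|(b_Q)_j|$, Lemma \ref{lem:diff} a) applies to $b_Q$. It shows that $\lambda^t\approx_*\lambda$, so $v_Q$ is of type $(1,\lambda)$ with $\lesssim_*$ constants. Part b) then gives $|(b_Q)_j|\lesssim_*W_j[g_Q]$. In the same way, treating $\Delta a$ as a source, we get $|(a-\bar a)_j|\lesssim_*W_j[1]$. Also $X_j\ne0$ only where $r_j\approx_*\lambda$. With $B_Q=\lambda^{-2/3}P_\lambda*g_Q$, and with $\lesssim_*$ constants from now on in $O_\lambda$,
\[
b_Q=O_\lambda(B_Q),\qquad R_Q=O_\lambda(\lambda B_Q),\qquad a-\bar a=O_\lambda(\lambda^{-2/3}).
\]
Sums over $Q$ now run over the large cubes. We have $\sum B_Q\lesssim\lambda^{-2/3}(\lf)^{5/3}\le\lambda$. Let $b=\sum b_Q$ and $U=a+b$. Then $\NN(U)=-\PP\Div R$, where
\[
R=\sum_QR_Q-\sum_{Q\ne Q'}b_Q\otimes b_{Q'}-(a-\bar a)\otimes b-b\otimes(a-\bar a)+\nabla b+\nabla b^T .
\]
Put $\varrho=\sum_Q(\lambda1_{x\notin Q^\circ}+\lambda^{-2/3})B_Q$. Then $R-\sum R_Q=O_\lambda(\varrho)$, and
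\begin{equation}\label{errors}
\textstyle\sum_Q\big(|\varphi_QR-R_Q|+|R_Q||\nabla(U-v_Q)|\big)\lesssim_*\varrho .
\end{equation}
By \eqref{weight}, for $\theta\in\{0,1/3\}$,
\[
\int_{|x-x'|\ge d}\lambda(x)^\theta P_{\lambda(x)}(x-x')\,dx\lesssim\lambda(x')^\theta\min\{1,\lambda(x')/d\}^{1/2}.
\]
Hence $\|R\|_{L^1}\lesssim_*E$. Together with \eqref{strips} this also gives $\int\varrho\lesssim_*(J^{-1/4}+\lambda_*^{-1/3})E=o(E)$.

\emph{Step 5: realization.} On $[0,t_*]$ we use Proposition \ref{prop:transfer} to reach the solution $u^1$ with datum $u^L$, at a cost $\lesssim E(u,L)$. On $[t_*,2t_*]$ we glue $u^1$ to $U$. Recall that $R_Q=0$ for $t\le2t_*$. So Lemmas \ref{lem:diff} a) and \ref{lem:pot} apply to $U-u^1$ with $g=g'+g''$, where
\[
\textstyle g'=\sum_{Q\ \rm small}\sum_jr_j^{2/3}1_Q1_{\lambda_L<r_j\le\lambda}|u_j|,\qquad g''=\lambda^{-1/3}\varrho\lesssim(\lf)^{5/3}.
\]
By \eqref{lowRe} and \eqref{peak}, $\|g'\|^2/E\to0$ as $\Lambda\to\infty$. Also $\int(g'')^{6/5}\lesssim\int\varrho=o(E)$.

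Let $\hat U=u^1+\chi_1(t)(U-u^1)$, where $\chi_1$ rises from $0$ to $1$ inside $(t_*,2t_*)$. Then $\NN(\hat U)=-\PP\Div\hat R$. We have $\hat R=R$ for $t\ge2t_*$, and $\hat R=O_\lambda(\lambda^{1/3}g^\sharp)$ before. By H\"older's inequality, the integral of $\lambda^{1/3}g^\sharp$ over the large $Q^*$ is $o(E)$. With \eqref{errors} this shows that the numbers
\[
\delta_Q=\sup_t\int|\varphi_Q\hat R-R_Q|+\int_{t_*}^T\Big|p_Q+\int\varphi_Q\hat R:\nabla\hat U\Big|\,dt
\]
satisfy $\sum\delta_Q=o(E)$. The supremum in time is harmless because the majorants are transported functions. On the small $Q^*$ we have $|\hat R|\le C(\lambda^*)((\lf)^{5/3}+(g')^\sharp)$, so $\iint|\hat R|^2=o(E)$ there by \eqref{lowRe}. Define
\[
\hat e_Q(t)=e_Q(0)+C\delta_Q-\int_{t_*}^t\!\int\varphi_Q\hat R:\nabla\hat U\ \ge\ e_Q(t)+(C-1)\delta_Q .
\]
For small $c_1$ and large $C$, these functions satisfy \eqref{budget}. They are comparable with $|Q|^{5/3}$, with constants independent of $\eta$ and $\lambda_*$. Proposition \ref{prop:jets} gives $z$, $R^\natural$ and a path from $u^1(t_*)$ to $u^+=U(T)+z(T)$. Its cost is $\lesssim\sum e_Q(0)+o(E)\lesssim L^{-1/2}E$.

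\emph{Step 6: the shadow.} We take $U+z$, with $z=0$ before $t_*$. Its stress is $R+R^\natural-z\otimes(U-\hat U)-(U-\hat U)\otimes z$, so (S1) holds. By \eqref{drop}, \eqref{errors} and Proposition \ref{prop:jets} a), b),
\[
\loss\ge\tfrac12\|u-u^L\|^2+\sum_Q\int_0^Tp_Q-o(E).
\]
For large $L$ this is $\gtrsim E$, by \eqref{EQ} and \eqref{gain}. The field $u-U(0)$ is built from subsets of $\{r_j\le\lambda\}$, so \eqref{removed} gives (S2). The bound $|(b+z)_j|\lesssim_*W_j[g_*]$ gives $\QQ(b+z)+\|\nabla(b+z)\|^2\lesssim_*\int(\lf)^2\lesssim_*E$. Now (S3) and (S4) follow from Lemma \ref{lem:local} for $a$, from \eqref{mass}, and from $\|u-a(0)\|^2\lesssim_*E\lesssim\loss$.
\end{proof}

\section{Global Solution and Generic Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal E=1+\|u_0\|^2+\int_0^{T+1}\|f\|_{V'}^2$. Fix a large $L$ and the corresponding $\Lambda$. Fix $S_0$ so that Propositions \ref{prop:transfer} and \ref{prop:harvest} apply for $S\ge S_0$ and $\|u\|^2\le\mathcal E$, with durations less than $1$. Let $N\gg S_0$ be dyadic. Constants may now depend on everything except $N$.

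\emph{Step 1: the rule.} For $S\le N$ put $x_I=\min\{r_I^{-2},N\}/S$ and
\[
\hat\Theta(u,S)=\sum_Ie_I\min\{x_I^{3/2},x_I^{1/2}\}+C\mathcal E\,(S_0/S)^{3/2}\ \ge\ \Theta(u,S).
\]
Then $S^{3/2}\hat\Theta$ increases with $S$, and $S^{1/2}\hat\Theta$ decreases. Call $S\le N$ \emph{active} if $E(u,S)>\Lambda\hat\Theta(u,S)$. We choose $C$ so that no $S\le S_0$ is active.

Given the current state $u_k$, make a plain step of level $S_k=N$ if no level is active. Otherwise let $S_k$ maximize $S^{1/2}E(u_k,S)$ over the active levels. Write $E_k=E(u_k,S_k)$. Treating active and inactive levels separately, we see that \eqref{peak} holds, and that
\begin{equation}\label{fastside}
E(u_k,LS_k)\le L^{-1/2}E_k\quad\text{if }LS_k\le N .
\end{equation}
In this case make the step of Proposition \ref{prop:harvest}.

Let $T_k$ and $\loss_k$ be the duration and the loss, and put $G_k=\loss_k+\int\|\nabla U\|^2+T_k$, the integral being over the step. The energy identity for the shadows gives
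\begin{equation}\label{energy}
\|u_k\|^2+\sum_{i<k}\Big(2\loss_i+\int\|\nabla U\|^2\Big)\le\mathcal E .
\end{equation}
So the rule can always be applied. Since $T_k\ge c/N$, finitely many steps cover $[0,T]$, and $\sum G_k\lesssim1$. By \eqref{fastside}, the steps with $LS_k\le N$ cost at most $C L^{-1/2}\mathcal E$ in total, with an absolute $C$. It remains to show that the cost of the other steps tends to $0$ as $N\to\infty$.

For every step,
\begin{equation}\label{onsager}
T_k\sum_{S_0\le S\le S_k}SE(u_k,S)\lesssim G_k .
\end{equation}
Indeed, the active levels contribute $\lesssim E_k\lesssim\loss_k$. The inactive ones contribute at most a constant times $\hat\Theta(u_k,S_k)+\sum e_I\min\{1,r_I^{-2}/S_k\}+T_k$. The last two terms are $\lesssim G_k$ by (S4). The first is at most $E_k$ if $S_k$ is active, and is controlled by the last two if the step is plain. In particular $E_k\lesssim G_k$.

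\emph{Step 2: a level with small flux.} Let $S_0\le\sigma\le\sqrt N$ be dyadic, and put $\tau=c/(10\sigma)$. Call a step \emph{short} if $T_k\le\tau$; then $\sigma\le S_k$. Let $\Pi$ be the projection onto frequencies $\ge\sqrt\sigma$, and set
\[
Y_k=\loss_k+\int\|\nabla\Pi U\|^2,\qquad Y(\sigma)=\sum_{\rm short}Y_k .
\]
We claim that $\sum_\sigma Y(\sigma)\lesssim1$.

Consider a \emph{window} of consecutive short steps, of total duration at most $c/\sigma$, starting at $u_i$. Let $A$ be the solution with datum $u_i^\sigma$. By Lemmas \ref{lem:local} and \ref{lem:trunc}, $\|\nabla A\|_\infty\lesssim\sigma$ and $\|\nabla^2A\|^2\lesssim\sigma^2E(u_i,\sigma)+1$. Over the step $k$, including its initial jump, $\frac12\|U-A\|^2$ changes by
\[
-\loss_k-\int\|\nabla(U-A)\|^2-\iint\big((U-A)\otimes(U-A)+R\big):\nabla A+\langle u_k-U(0),A\rangle .
\]
By (S1) and (S2), the term with $R$ and the last term are $\lesssim(\sigma/S_k)E_k+T_k\sup\|\nabla^2A\|^2/\sigma$. At intermediate times the same identity holds with $-\loss_k$ replaced by a quantity at most $CE_k$. Gronwall's lemma and $\|\nabla\Pi A\|^2\lesssim\|\nabla^2A\|^2/\sigma$ give
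\begin{equation}\label{window}
\sum_{\rm window}Y_k\lesssim E(u_i,\sigma)+\sigma^{-2}+\sum_{\rm window}\frac\sigma{S_k}E_k .
\end{equation}

Divide each maximal run of short steps into blocks of duration in $[\tau,2\tau]$ and a shorter remainder. In each block mark a step that minimizes $E(u_k,\sigma)$. Start a window at each marked step and at the beginning of each run. These windows last at most $4\tau$, and there are $\lesssim\sigma$ of them. We sum \eqref{window} over all windows and all $\sigma$. The last two terms give a bounded total. For the first term there are three cases.
\begin{itemize}
\item The marked steps give at most $\sum_\sigma\sum_{\rm short}\tau^{-1}T_kE(u_k,\sigma)$, which is bounded by \eqref{onsager}.
\item If a run follows a step $k$ that is not short, then $\sigma\gtrsim S_k$. By (S3) and \eqref{mass}, $E(u_{k+1},\sigma)\lesssim(S_k/\sigma)^2E_k+\sigma^{-2}$. The total is again bounded.
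\item At the initial time, $E(u_0,\sigma)\lesssim\sigma^{-2}$.
\end{itemize}
This proves the claim. We fix $\sigma$ with $Y(\sigma)\lesssim1/\log N$.

\emph{Step 3: the remaining cost.} For large $N$, all steps with $LS_k>N$ are short. Those given by Proposition \ref{prop:harvest} cost $\lesssim E_k\lesssim\loss_k$ each, hence $\lesssim Y(\sigma)$ in total.

A plain step costs $\lesssim E_k\lesssim\Theta(u_k,N)+N^{-3/2}$. Its shadow satisfies
\[
\Theta(u_k,N)\lesssim\loss_k+N^{-3/2}\|\nabla U(0)\|\,\|\nabla^2U(0)\| .
\]
Lemma \ref{lem:local} gives $\|\nabla U(0)\|^2\lesssim NG_k$ and $\|\nabla^3U(t)\|^2\lesssim N^3G_k$. It also gives
\[
\|\nabla^2U(0)\|^2\lesssim1+N\int\big(\sigma\|\nabla U\|^2+\|\nabla\Pi U\|\,\|\nabla^3U\|\big)\lesssim N^{3/2}G_k+N^2(G_kY_k)^{1/2}.
\]
Hence $\Theta(u_k,N)\lesssim Y_k+N^{-1/4}G_k+G_k^{3/4}Y_k^{1/4}$. There are $\lesssim N$ plain steps. By H\"older's inequality they cost $\lesssim(\log N)^{-1/4}$ in total. Taking first $L$ and then $N$ large completes the proof.
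\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
a) We may assume $f\in C_c^\infty((0,\infty)\times\T^3)$. The local strong solution is smooth for small positive times. Apply Theorem \ref{thm:main} from such a time up to a large $T$, with $f=0$ after $T/2$. By the energy identity, $\|\nabla u(t_1)\|^2\lesssim1/T$ for some $t_1\in(T/2,T)$. Cut off $\tilde f$ smoothly in a very short interval after $t_1$. The solution stays small in $V$, so it is global and lies in $L^\infty V\cap L^2V$.

b), c) Let $u_*$ be one of these solutions, with data $d_*$. Since $u_*\in L^4V$, the weak--strong estimate gives
\[
\|u-u_*\|_{L^\infty H\cap L^2V}\le C(d_*)\|d-d_*\|_{H\times\mathcal F}
\]
for every Leray--Hopf solution $u$ with data $d$. We take $C(d_*)\ge1$. Let $O_n$ be the union of the open balls with centres $d_*$ and radii $1/(nC(d_*))$. By a), $O_n$ is open and dense in $H\times\mathcal F$, and so is its section at each $u_0\in V$. If $d\in\bigcap O_n$, then one sequence of strong solutions converges in $L^\infty H\cap L^2V$ to every Leray--Hopf solution with data $d$. This gives uniqueness, continuity in time and the energy equality. Solutions with data in the same ball of $O_n$ are within $2/n$ of each other, which gives continuous dependence. The last assertion of c) follows from the Kuratowski--Ulam theorem.
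\end{proof}

\section{Appendix}

Put $\tilde v_j=\sum_{|k-j|\le3}\Delta_kv_k$ and $z_{<j}=\sum_{k<j-5}\Delta_kz_k$, and let $\mathcal K_j(z)=\sum_{k\ge j-5}(r_k/r_j)K_j*|z_k|$. For divergence-free $v$ and $z$,
\begin{align}
|\Delta_j\PP(v\cdot\nabla z)-v\cdot\nabla z_j|&\lesssim\|\nabla v\|_\infty\mathcal K_j(z)+K_j*(|\tilde v_j||\nabla z_{<j}|),\label{A1}\\
|\Delta_j\PP(z\cdot\nabla v)|&\lesssim\|\nabla v\|_\infty\mathcal K_j(z)+K_j*(|\nabla\tilde v_j||z_{<j}|).\label{A2}
\end{align}
To see this, expand $z=\sum\Delta_kz_k$. For $|k-j|\le5$ use the kernel of $\Delta_j\PP$ and the Lipschitz bound on $v$. For $k>j+5$ only $\tilde v_k=O(r_k\|\nabla v\|_\infty)$ contributes, and we use the divergence form. For $k<j-5$ only $\tilde v_j$ contributes. Taking $z=v$ in \eqref{A1} gives
\begin{equation}\label{A3}
|\Delta_j\PP(v\cdot\nabla v)-v\cdot\nabla v_j|\lesssim\|\nabla v\|_\infty\mathcal K_j(v).
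\end{equation}
Let $W_j$ be one of $w_j$, $W_j[g]$ and $r_j^{-2/3}\lambda^{5/3}$. Then
\begin{equation}\label{A4}
\sum_{k\ge j-5}\frac{r_k}{r_j}K_j*W_k\lesssim W_j,\qquad W_j(y)\lesssim W_j(x)\big(1+|x-y|/\lambda(x)\big)^C .
\end{equation}
The second bound follows from \eqref{weight}. For the first, if $r_j\ge\lambda(x)$, use $w_k\le S(\lambda r_k)^{1/2}$, $W_k[g]\lesssim r_k^{-2/3}P_{r_k}*g$ and $K_j*P_{r_k}\lesssim P_{r_j}$, together with the maximal bound in \eqref{weight}. The maximal bound also covers the third family for all $j$. If $r_j<\lambda(x)$, use $w_k\le Sr_k(r_k/\lambda)^m$ and $W_k[g]\lesssim(r_k/\lambda)^m\lambda^{-2/3}P_\lambda*g$. These functions grow at most polynomially at the scale $\lambda(x)$.

\begin{proof}[Proof of Lemmas \ref{lem:local} and \ref{lem:diff}]
Let $h(t)=\sup_{j,x}|z_j|/W_j$, which is finite for smooth $z$. In case b) of Lemma \ref{lem:diff}, with $\ell=r_j\vee\lambda$,
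\[
|z_{<j}|+\ell|\nabla z_{<j}|\lesssim h\,\ell^{-2/3}P_\ell*g,\qquad|\tilde v_j|/\ell+|\nabla\tilde v_j'|\lesssim(r_j/\ell)^m .
\]
In case a), $|z_{<j}|+r_j|\nabla z_{<j}|\lesssim hW_j$, and the Lipschitz bounds suffice. So \eqref{A1}, \eqref{A2} and \eqref{A4} give
\[
|(\partial_t+v\cdot\nabla-\iota\Delta)z_j|\lesssim(1+h)W_j .
\]
Integrate along the backward characteristics from $x$, which are stochastic if $\iota=1$. They stay within $O(\lambda(x)+\sup|B|)$ of the trajectory of $\bar a$, where $B$ is the driving Brownian motion. Since $\lambda\gtrsim1$, \eqref{A4} shows that the expectation of $W_j$ along them is $\lesssim W_j(t,x)$. Hence $h(t)\lesssim1+\int_0^th$, and Gronwall's lemma applies. In case a), if $z$ is Lipschitz, then $|z|\lesssim\sum\min\{r_j,r_j^{-2/3}\lambda^{5/3}\}\lesssim\lambda$. So the logarithm of a smooth version of $\lambda$ changes at a bounded rate along $\bar a+z$.

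The same argument with \eqref{A3} and $w_j$ gives $h(t)\lesssim1+S\int_0^th^2$ in Lemma \ref{lem:local}. This bounds $\nabla v$ on $[0,c/S]$. Taking $L^4$ and $L^2$ norms in \eqref{A3}, and summing with positive powers of $2^j$, gives the upper bounds on $\QQ(v)$ and $\|\nabla^iv\|$. For the lower bounds, use
\[
\tfrac d{dt}\|\nabla^iv\|^2\ge-CS\|\nabla^iv\|^2-2\|\nabla^{i+1}v\|^2-C_f
\]
and $\|\nabla^{i+1}v\|\lesssim\sqrt S\|\nabla^iv(0)\|+C_f$, and decrease $c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pot}]
The $j$-th blocks of $\PP\Div Z_0$ and $\PP\Div R$ are $\lesssim W_j[g^\sharp]$. So Lemma \ref{lem:diff} b) gives $|z_j|\lesssim(r_j/\ell)^m\ell^{-2/3}g^\sharp$, and the equation gives the same bound for $D_tz_j$ at a lower order. The bounds on $z$ and $D_tz$ follow. Put
\[
F=R+z\otimes z-\nabla z-\nabla z^T+\sum_k(\tilde a_k\otimes\Delta_kz_k+\text{transpose}).
\]
Then $F=O_\lambda(\zeta)$, because $\sum_{r_k\ge\lambda}(\lambda r_k)^{1/2}r_k^{-2/3}\lesssim\lambda^{1/3}$. Let $D_tZ^1=-F$ with $Z^1(0)=Z_0$, so that $Z^1=O_\lambda(\zeta)$. The field $z'=z-\PP\Div Z^1$ vanishes initially, and
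\[
D_tz_j'=a\cdot\nabla z_j-\Delta_j\PP\Div\sum_{k\le j+5}\big((a-\tilde a_k)\otimes\Delta_kz_k+\text{transpose}\big)-[a\cdot\nabla,\Delta_j\PP\Div]Z^1 .
\]
This does not change if a constant is subtracted from $a$. Fix $x_0$ and put $\lambda_0=\lambda(x_0)$. We claim that, up to a power of $1+|x-x_0|/r_j$,
\begin{equation}\label{A5}
|D_tz_j'(x)|\lesssim r_j^{-1}\zeta(x_0)\min\{(r_j/\lambda_0)^{m-5},(\lambda_0/r_j)^{1/42}\}.
\end{equation}
For $r_j\le\lambda_0$ this follows from the derivative bounds. Let $r_j>\lambda_0$; we suppress the same powers below. For $k\le j$ we have $|a_k|\lesssim(\lambda_0r_k)^{1/2}$. For $k>j$, H\"older's inequality and \eqref{weight} give
\[
|a_k|\lesssim\min\{r_k,\,r_k^{1/2}K_k*\lambda^{1/2}\}\lesssim\min\{r_k,(\lambda_0r_k)^{1/2}(r_j/r_k)^{9/10}\}.
\]
Summing over $k$, we get $|a(x)-a(x_0)|+\lambda(x)\lesssim\varpi:=\lambda_0^{5/14}r_j^{9/14}$. The first two terms of $D_tz_j'$ are therefore $\lesssim\varpi r_j^{-5/3}g^\sharp(x_0)$. The commutator, written in divergence form, is $\lesssim\varpi^{4/3}r_j^{-2}g^\sharp(x_0)$. This proves \eqref{A5}.

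Integrating along trajectories gives the same bound for $z_j'$. So $Z=Z^1+\sum\RR\Delta_jz_j'$ is $O_\lambda(\zeta)$, and $z=\PP\Div Z$. Finally $|[a\cdot\nabla,\RR\Delta_j]z_j'|\lesssim r_jK_j*|z_j'|$, so $|D_tZ|\lesssim\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mikado}]
Take finitely many $k\in\mathbb Z^3$ such that $\Id$ is interior to the cone generated by the $k\otimes k$. Take periodic functions $\theta_k$ with disjoint supports, invariant along $k$, with $\langle\theta_k\rangle=0$ and $\langle\theta_k^2\rangle=1$. Let $\curl\psi_k=\theta_kk$ and $n_k=(\det\nabla\xi)(\nabla\xi)^{-1}k$. We can write $\vartheta^2(\Id-\tilde R)=\sum a_k^2n_k\otimes n_k$, where $a_k/\vartheta$ is a smooth function of $\tilde R$ and $\nabla\xi$. Put
\[
A=\frac1N\sum_ka_k\nabla\xi^T\psi_k(N\xi),\qquad w=\curl A=\sum_ka_k\theta_k(N\xi)n_k+O\Big(\frac{\bar\vartheta}{Nl}\Big).
\]
The field $(\theta_k^2-1)(N\xi)n_k$ is also the curl of an $O(1/N)$ field. Hence $w\otimes w-\vartheta^2(\Id-\tilde R)$ is a divergence-free matrix plus $O(\bar\vartheta^2/(Nl))$. Next,
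\[
\partial_tw+\Div(v\otimes w+w\otimes v)=\curl(D_tA+\nabla v^TA)+2w\cdot\nabla v,\qquad w\cdot\nabla v_i=\Div(A\times\nabla v_i),
\]
and $|A|+|D_tA|\lesssim\bar\vartheta/N$. The remaining stresses are $(u-v)\otimes w$, its transpose, and $\nu\nabla w=O(\nu N\bar\vartheta)$.
\end{proof}

\end{document}
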